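\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{deef}[thm]{Definition}
\newtheorem{deefi}[thmi]{Definition}
\theoremstyle{remark}
\newtheorem{remarki}[thmi]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ko}{\mathbb{K}}
\newcommand{\Bo}{\mathbb{B}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Li}{\mathrm{Li}}
\renewcommand{\epsilon}{\varepsilon}
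\renewcommand{\phi}{\varphi}

\title[Quantum expanders and $\theta$-summability]{Quantum expanders and the $\theta$-summability problem in $K$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the $\theta$-summability problem in $K$-homology in the negative. Every separable $C^*$-algebra is $KK$-equivalent to a separable unital $C^*$-algebra on which all $\theta$-summable Fredholm modules, bounded or unbounded, have vanishing index pairing. No dense subalgebra is fixed in advance, and $\theta$-summability can be replaced by any prescribed decay of singular values. For a finitely generated $C^*$-algebra built from quantum expanders we determine exactly which classes are summable. Its $K$-homology is the group of all integer sequences, the finitely summable classes are those of at most polynomial growth, and the $\theta$-summable classes are those of at most exponential growth. We also show that the degree of summability of a $C^*$-algebra is not a homotopy invariant.
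\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In this paper we construct $K$-homology classes that have no $\theta$-summable representative. By a theorem of Baaj-Julg \cite{BJ}, every $K$-homology class of a separable $C^*$-algebra is represented by an unbounded Fredholm module $(\pi,\He,D)$. The theorem gives no control over the eigenvalues of $D$, and the index formulas of noncommutative geometry need such control. Connes introduced $\theta$-summability \cite{Connesentire} to cover infinite-dimensional situations, in which finite summability is too much to ask for. It only requires the heat operator $e^{-tD^2}$ to have finite trace, and this suffices for the characters of Connes and of Jaffe-Lesniewski-Osterwalder \cite{JLO}.

Our starting point is the work of Goffeng-Mesland \cite{GM}, who ask whether a given $K$-homology class admits a finitely summable or a $\theta$-summable representative. They give a positive answer for the odd classes of Cuntz-Krieger algebras, and they point out in \cite[Subsection 2.3]{GM} that no counterexample to the $\theta$-summability problem was known. They also ask for obstructions to the summability of bounded Fredholm modules, and whether the degree of summability is a homotopy invariant. We provide the counterexample, by means of an obstruction that applies to bounded Fredholm modules, and we settle the question on homotopy invariance.

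The difficulty is that summability is only required on \emph{some} dense subalgebra. Consider $C(\N\cup\{\infty\})$, whose even $K$-homology is the group of all integer sequences. A rapidly growing sequence gives a class that is far from summable on the generator $n\mapsto 1/n$. But a small perturbation makes this generator eventually constant, and on eventually constant functions every class has a representative with finite rank commutators. We will use quantum expanders to build a noncommutative version of $\N\cup\{\infty\}$ in which no small perturbation of the generators can merge an isolated point with the rest of the space.

\subsection*{Preliminaries}

We use the terminology of \cite{GM}, and refer to \cite{Blackadar,HR} for $K$-homology and $KK$-theory. Hilbert spaces are separable. A \emph{bounded Fredholm module} $(\pi,\He,F)$ over a $C^*$-algebra $B$ consists of a representation $\pi$ on $\He$ and an operator $F\in\Bo(\He)$ such that $[F,\pi(b)]$, $\pi(b)(F^2-1)$ and $\pi(b)(F-F^*)$ are compact for $b\in B$. In an \emph{unbounded Fredholm module} $(\pi,\He,D)$, the operator $D$ is self-adjoint, $\pi(b)(D+i)^{-1}$ is compact for $b\in B$, and the Lipschitz algebra is dense. The latter consists of those $b$ for which $\pi(b)$ preserves the domain of $D$ and $[D,\pi(b)]$ is bounded. If $\pi$ is faithful we speak of a \emph{spectral triple}. Even modules carry a grading for which $\pi$ is even and the operator is odd. The index pairing of $x\in K^*(B)$ with $\xi\in K_*(B)$ is denoted by $\langle x,\xi\rangle$.

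For a compact operator $T$ and $r>0$, let $N(T;r)$ be the number of singular values of $T$ that exceed $r$. It equals the least codimension of a closed subspace on which $\|T\zeta\|\leq r\|\zeta\|$. We will use without comment that $N(T^*;r)=N(T;r)$, that
\[N(T+T';r+r')\leq N(T;r)+N(T';r'),\]
and that $N(XTY;Cr)\leq N(T;r)$ if $\|X\|\|Y\|\leq C$.

\begin{deefi}
A \emph{rate} is a non-increasing function $\Phi:(0,\infty)\to[1,\infty)$. We let $\J_\Phi$ denote the two-sided $*$-ideal of compact operators $T$ for which there is a $C>0$ with
\[N(T;r)\leq C\,\Phi(r/C)\quad\mbox{for all } r>0.\]
A bounded Fredholm module is \emph{$\J_\Phi$-summable} if the $*$-algebra
\[\{b\in B:\ [F,\pi(b)],\,[F,\pi(b^*)]\in\J_\Phi\}\]
is dense in $B$. An unbounded Fredholm module is \emph{$\J_\Phi$-summable} if $\pi(b)(D+i)^{-1}\in\J_\Phi$ for all $b$ in a dense subalgebra.
\end{deefi}

\emph{Finite summability} means $\J_\Phi$-summability with $\Phi(r)=1+r^{-p}$ for some $p>0$, and \emph{$\theta$-summability} is the case $\Phi(r)=\exp(r^{-2})$. In the latter case $\J_\Phi$ is the ideal $\Li^{1/2}$ of operators whose $k$-th singular value is $O((\log k)^{-1/2})$. For an unbounded module with $\pi$ unital, $\theta$-summability says that $\mathrm{Tr}(e^{-tD^2})<\infty$ for some $t>0$.

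The definition in \cite{GM} also imposes summability conditions on $F^2-1$ and $F-F^*$. Omitting them makes our negative results stronger. It has no effect on our positive results, where $F=F^*$ and $F^2-1$ has finite rank.

\subsection*{Known obstructions to summability}

Finitely summable bounded representatives are known to exist for AF-algebras and closed manifolds \cite{Rave}, for boundary crossed products of many hyperbolic groups \cite{EN}, and for Cuntz-Krieger and Ruelle algebras \cite{GM,Ger}. Deeley-Goffeng-Lorenzo \cite{DGL} recently constructed finitely summable unbounded representatives for crossed products by nilpotent groups. They also showed that the existence of such representatives is not invariant under $KK$-equivalence.

We know of three kinds of obstructions, and none of them reaches $\theta$-summability. First, Connes \cite{Connestrace} proved that a finitely summable spectral triple on a unital $C^*$-algebra gives rise to a tracial state. This was extended to subexponential growth of the eigenvalue counting function in \cite{GRU}. It does not apply to bounded modules, nor to $\theta$-summable ones, as the Cuntz-Krieger algebras show. Second, Puschnigg \cite{Puschnigg} obtained obstructions for higher rank lattices. They concern finite summability on one particular subalgebra, the group ring. Third, \cite[Lemma 6]{GM} uses the work of Douglas-Voiculescu \cite{DV} to exhibit a class on $\bigoplus_j C(S^{2j-1})$ that is not finitely summable on any dense subalgebra. According to \cite{DGL} this is the only known example of its kind. That class is $\theta$-summable, because each smooth compactly supported function has its commutator in some Schatten ideal.

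\subsection*{Content and organization of the paper}

Our main result is the following.

\begin{thmi}
\label{main}
Let $\Phi$ be a rate and $B$ a separable $C^*$-algebra. There is a separable unital $C^*$-algebra $E$, which is $KK$-equivalent to $B$, such that every $\J_\Phi$-summable Fredholm module over $E$, bounded or unbounded, even or odd, has zero index pairing with $K_*(E)$.
\end{thmi}

For $B=\C$ and $B=C(\T)$ a class is determined by its index pairing. We therefore obtain:

\begin{cori}
\label{maincor}
There is a separable unital $C^*$-algebra $E$ which is $KK$-equivalent to $\C$, such that no non-zero class in $K^0(E)\cong\Z$ has a $\theta$-summable representative. There is also one with $K^0(E)\cong K^1(E)\cong\Z$ on which no non-zero class of either parity has a $\theta$-summable representative.
\end{cori}

The algebra $E$ is assembled from a model algebra $A$ that does not depend on $\Phi$ or $B$. On the model, both summability problems can be solved completely.

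\begin{thmi}
\label{model}
There is a finitely generated, unital, residually finite-dimensional $C^*$-algebra $A$, which is $KK$-equivalent to $C(\N\cup\{\infty\})$, and there are projections $e_0=1,e_1,e_2,\ldots$ in $A$ such that
\[K^0(A)\to\prod_{n\geq0}\Z,\qquad x\mapsto (m_n(x))_{n\geq 0},\qquad m_n(x):=\langle x,[e_n]\rangle,\]
is an isomorphism and the following holds for every $x\in K^0(A)$.
\begin{enumerate}
\item The class $x$ has a finitely summable representative if and only if $m_n(x)=O(n^C)$ for some $C>0$.
\item The class $x$ has a $\theta$-summable representative if and only if $m_n(x)=O(C^n)$ for some $C>0$.
\end{enumerate}
Both statements hold for bounded Fredholm modules, for unbounded Fredholm modules and for spectral triples.
\end{thmi}

For instance, the class with $m_n=n!$ is not $\theta$-summable. In the opposite direction, all obstructions can be removed by a homotopy equivalence.

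\begin{thmi}
\label{homotopy}
Every separable $C^*$-algebra is homotopy equivalent to a separable $C^*$-algebra on which every $K$-homology class is represented by a bounded Fredholm module with $F=F^*$, $F^2=1$ and finite rank commutators on a dense $*$-subalgebra.
\end{thmi}

The degree of summability of a class is the infimum of those $p$ for which it has a bounded representative that is summable for the $p$-th Schatten ideal. The degree of an algebra is the supremum over its classes \cite{GM}. By Corollary \ref{maincor} and Theorem \ref{homotopy}, a single homotopy type contains algebras of degree $0$ and of degree $\infty$.

\begin{remarki}
The algebra $E$ in Theorem \ref{main} has to depend on $\Phi$ in general. Indeed, if $(b_k)$ is a dense sequence in a $C^*$-algebra, closed under adjoints, then a given module $(\pi,\He,F)$ is $\J_\Phi$-summable for $\Phi(r)=1+\sum_{k\leq 1/r}N([F,\pi(b_k)];r)$.
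\end{remarki}

\begin{remarki}
Theorem \ref{main} makes no assertion about classes with zero index pairing, such as torsion classes. Nor does it settle the $\theta$-summability problem for nuclear $C^*$-algebras, since direct sums of expanders are a standard source of non-exact $C^*$-algebras \cite{Wassermann}.
\end{remarki}

\begin{remarki}
Several ingredients have a history. Spectral gaps were used to separate finite-dimensional representations by Voiculescu \cite{VoiT}, Wassermann \cite{Wassermann}, Junge-Pisier \cite{JP} and Pisier \cite{Pisier}. The associated spectral projections appear as $K$-theoretic obstructions in the work of Higson-Lafforgue-Skandalis \cite{HLS} and Ozawa \cite{Ozawa}. Deducing eigenvalue inequalities from a non-zero index is the method of Vafa-Witten \cite{VW}, brought to noncommutative geometry by Moscovici \cite{Moscovici}. The discretized homotopy in Lemma \ref{blocks} is in the spirit of \cite{VoiQD}. The new point is a family of representations that remain isolated under all perturbations of a fixed size, and yet support index pairings of arbitrary growth.
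\end{remarki}

In Section \ref{sectioncounting} we bound an index pairing by the number of large singular values of a commutator. Section \ref{sectionexpanders} introduces the matrix tuples from which $A$ is built, and contains the key estimate, Lemma \ref{gap}. Theorem \ref{model} is proved in Section \ref{sectionmodel}. In Section \ref{sectionmain} we show that the obstruction persists when the model sits inside a larger algebra as a corner of an ideal, and deduce Theorem \ref{main}. The proof of Theorem \ref{homotopy} is independent of the rest and is placed in the Appendix.

\section{Index pairings and singular values}
\label{sectioncounting}

This section collects the two facts about Fredholm modules that we need. Throughout it, $B$ is a unital $C^*$-algebra.

\subsection{Reduction to bounded modules}

The next lemma is a variant of well known results on the bounded transform, cf. \cite[Chapter IV.8]{Connesbook}.

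\begin{lem}
\label{reduction}
If $x\in K^*(B)$ has a $\J_\Phi$-summable representative, bounded or unbounded, then it has a bounded $\J_\Phi$-summable representative $(\pi,\He,F)$ with $\pi$ unital. If the given representative is unbounded, one can arrange that $F=F^*$ and that $F^2-1$ has finite rank.
\end{lem}

\begin{proof}
Set $p:=\pi(1)$. A bounded module can be compressed to $p\He$, since $[pFp,\pi(b)]=p[F,\pi(b)]p$.

Let $(\pi,\He,D)$ be unbounded. A dense subalgebra contains an invertible element, so $p(D+i)^{-1}\in\J_\Phi$. If $b$ is a self-adjoint Lipschitz element close to $1$, then $p$ is a Riesz projection of $\pi(b)$. Hence $p$ preserves the domain of $D$ and $[D,p]$ is bounded. The operator $D':=pDp+(1-p)D(1-p)$ is therefore a bounded perturbation of $D$, and
\[p(D'+i)^{-1}=p(D+i)^{-1}\big(1+(D-D')(D'+i)^{-1}\big)\in\J_\Phi.\]
Restricting $D'$ to $p\He$, we may assume that $\pi$ is unital and $(D+i)^{-1}\in\J_\Phi$.

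Let $\psi$ be a smooth odd real function that equals $1$ on $[1,\infty)$, and set $F:=\psi(D)$. Let $b$ be Lipschitz. Since $\|[e^{itD},\pi(b)]\|\leq|t|\,\|[D,\pi(b)]\|$ and the Fourier transform of $\psi'$ is integrable, there is a $C_b>0$ such that $\|[\psi(D/\lambda),\pi(b)]\|\leq C_b/\lambda$ for all $\lambda\geq1$. The rank of $F-\psi(D/\lambda)$ is at most the number of eigenvalues of $D$ in $[-\lambda,\lambda]$. Thus
\[N\big([F,\pi(b)];C_b/\lambda\big)\leq 2N\big((D+i)^{-1};1/(2\lambda)\big),\qquad\lambda\geq1.\]
As $\|[F,\pi(b)]\|\leq C_b$, it follows that $[F,\pi(b)]\in\J_\Phi$.
\end{proof}

From now on we suppress $\pi$ from the notation when it is unital.

\subsection{An index estimate}

\begin{lem}
\label{indexestimate}
Let $(\pi,\He,F)$ be a bounded Fredholm module over $B$ with $\pi$ unital, and let $x$ be its class. There are $k_0\in\N$ and $r_0>0$ such that
\[|\langle x,[v]\rangle|\leq qk_0+N\big([F\otimes1,v];r_0\big)\]
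for all $q\geq1$ and every $v\in B\otimes M_q$ that is a projection in the even case, or a unitary in the odd case.
\end{lem}

\begin{proof}
Write $G:=F\otimes1$. In the even case take $r_0=1/4$. Since $F$ is unitary modulo compact operators, there is a closed subspace of finite codimension $k_0$ on which both $\|F\zeta\|$ and $\|F^*\zeta\|$ are at least $\|\zeta\|/2$. If $\zeta=v\zeta$ and $vG\zeta=0$, then $G\zeta=[G,v]\zeta$. The space of such $\zeta$ therefore meets trivially any subspace on which
\[\|G\zeta\|\geq\|\zeta\|/2\quad\mbox{and}\quad\|[G,v]\zeta\|\leq\|\zeta\|/4.\]
Hence its dimension is at most $qk_0+N([G,v];r_0)$. The same holds for $G^*$, because $[G^*,v]=-[G,v]^*$. This bounds both the kernel and the cokernel of the operator whose index is $\langle x,[v]\rangle$.

In the odd case set $P:=(1+G)/2$. Up to sign, the pairing is the index of $T_v:=vP+1-P$. A direct computation gives
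\[T_{v^*}T_v-1=\tfrac14(v+v^*-2)(1-G^2)+\tfrac12(v^*-1)[G,v]P.\]
With $k_0:=N(1-F^2;1/4)$ and $r_0:=(2+2\|F\|)^{-1}$ we obtain
\[\dim\ker T_v\leq N(T_{v^*}T_v-1;1/2)\leq qk_0+N([G,v];r_0).\]
Since $[G,v^*]=-v^*[G,v]v^*$, the same bound holds for $N(T_vT_{v^*}-1;1/2)$, and hence for $\dim\ker T_v^*$.
\end{proof}

\section{Perturbations of quantum expanders}
\label{sectionexpanders}

In this section we introduce two families of matrix tuples, $\alpha_n$ and $\beta_{n,j}$. The tuple $\alpha_n$ is almost contained in the direct sum $\bigoplus_j\beta_{n,j}$, and this will produce many $K$-homology classes. On the other hand, $\alpha_n$ remains disjoint from all the other tuples after any perturbation of a fixed size, and this will obstruct their summability.

\subsection{The standard tuples}

We write $\tr$ for the normalized trace on $M_n=M_n(\C)$, $\|\cdot\|_2$ for the unnormalized Hilbert-Schmidt norm and $e_{jj}$ for the diagonal matrix units. The existence of quantum expanders in all large dimensions is due to Hastings \cite{Hastings}. The following form of it is contained in \cite[Theorem 1.3]{Pisier}.

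\begin{thm}[\cite{Hastings,Pisier}]
There is an integer $k$ such that for every $n\geq1$ there are unitaries $U_1,\ldots,U_k\in M_n$ with
\[\Big\|\sum_{j=1}^kU_jTU_j^*\Big\|_2\leq\frac k2\|T\|_2\quad\mbox{for all $T\in M_n$ with $\tr(T)=0$.}\]
\end{thm}

For traceless $T$ it follows that $\|[U_j,T]\|_2\geq\|T\|_2/2$ for some $j$. Set $d:=2k$, and let $h_1^n,\ldots,h_d^n\in M_n$ be the real and imaginary parts of the $U_j$. These self-adjoint contractions satisfy
\begin{equation}
\label{expander}
\max_{1\leq i\leq d}\|[h_i^n,T]\|_2\geq\tfrac14\|T-\tr(T)1\|_2,\qquad T\in M_n.
\end{equation}

By a \emph{tuple} we mean a family $y=(y_0,\ldots,y_{d+1})$ of self-adjoint elements of norm at most $2$ in a unital $C^*$-algebra. The distance between two tuples is $\max_i\|y_i-y_i'\|$.

\begin{deef}
For $n\geq1$ and $1\leq j\leq n$ we define the following tuples in $M_n$:
\[\alpha_n:=(1,h_1^n,\ldots,h_d^n,0),\qquad\beta_{n,j}:=(1,h_1^n,\ldots,h_d^n,e_{jj}).\]
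The \emph{standard tuples} are the $\alpha_n$ and the multiples $s\beta_{n,j}$ with $s\in[0,1]$.
\end{deef}

Let $\beta_n:=\bigoplus_{j=1}^n\beta_{n,j}$, and let $W_n:\C^n\to(\C^n)^{\oplus n}$ be the isometry $\zeta\mapsto n^{-1/2}(\zeta,\ldots,\zeta)$. It intertwines all entries of $\alpha_n$ and $\beta_n$ except the last. As $\sum_j\|e_{jj}\zeta\|^2=\|\zeta\|^2$, we have
\begin{equation}
\label{almostcontained}
\|(\beta_n)_iW_n-W_n(\alpha_n)_i\|\leq n^{-1/2},\qquad 0\leq i\leq d+1.
\end{equation}

\subsection{A gap that survives perturbation}

\begin{deef}
Let $\cY_n$ be the set of tuples in $M_n$ at distance at most $1/32$ from $\alpha_n$. Let $\cZ_n$ consist of the tuples $y$ of Hilbert space operators that are of one of the following types:
\begin{enumerate}
\item[(i)] $\|y_0\|\leq3/4$;
\item[(ii)] $y$ is a tuple in $M_l$ at distance at most $1/32$ from $\alpha_l$, for some $l\neq n$;
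\item[(iii)] $y$ is a tuple in $M_l$ at distance at most $1/32$ from $s\beta_{l,j}$, for some $l$, $j$ and $s\in[1/2,1]$.
\end{enumerate}
\end{deef}

Every tuple at distance at most $1/32$ from a standard tuple other than $\alpha_n$ belongs to $\cZ_n$. If $y$ belongs to $\cY_n$ or is of type (ii) or (iii), then \eqref{expander} and the identity $\frac12\cdot\frac14-\frac2{32}=\frac1{16}$ give
\begin{equation}
\label{perturbedexpander}
\max_i\|[y_i,T]\|_2\geq\tfrac1{16}\|T-\tr(T)1\|_2
\end{equation}
for all matrices $T$ of the same size. In particular these tuples are irreducible.

\begin{lem}
\label{gap}
Let $y'\in\cY_n$, and let $y\in\cZ_n$ act on $\He$. For every linear map $T:\C^n\to\He$,
\[\|T\|_2\leq100\sqrt n\,\max_i\|y_iT-Ty_i'\|_2.\]
\end{lem}

\begin{proof}
Denote the maximum by $\delta$. If $y$ is of type (i), then
\[\delta\geq\|Ty_0'\|_2-\|y_0T\|_2\geq\big(\tfrac78-\tfrac34\big)\|T\|_2,\]
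and we are done. In the remaining cases $\He=\C^l$. Since $T$ has rank at most $n$, it suffices to prove that $\|T\|\leq100\delta$.

If $Y$ is a self-adjoint matrix, then $\|[Z,|Y|]\|_2\leq\|[Z,Y]\|_2$ for all $Z$. This is seen by writing $Z$ in an eigenbasis of $Y$ and using $\big||\lambda|-|\mu|\big|\leq|\lambda-\mu|$. We apply it to
\[Y=\begin{pmatrix}0&T\\T^*&0\end{pmatrix},\qquad |Y|=\begin{pmatrix}|T^*|&0\\0&|T|\end{pmatrix},\qquad Z=\begin{pmatrix}y_i&0\\0&y_i'\end{pmatrix}.\]
It shows that $\|[y_i,|T^*|]\|_2$ and $\|[y_i',|T|]\|_2$ are at most $\sqrt2\,\delta$. By \eqref{perturbedexpander}, each of $|T|$ and $|T^*|$ lies within $16\sqrt2\,\delta\leq23\delta$ of a scalar. Both have $\|T\|$ as an eigenvalue, so
\begin{equation}
\label{flat}
\mbox{all eigenvalues of $|T|$ and of $|T^*|$ are at least $\|T\|-46\delta$.}
\end{equation}

If $l\neq n$, one of these two matrices has a kernel, and $\|T\|\leq46\delta$. If $l=n$, then $y$ is of type (iii), so $\|y_{d+1}\|\geq3/8$ while $\|y'_{d+1}\|\leq1/8$. Using \eqref{flat} we get
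\[\delta\geq\|y_{d+1}T\|-\|Ty'_{d+1}\|\geq\tfrac38\big(\|T\|-46\delta\big)-\tfrac18\|T\|,\]
that is, $\|T\|\leq73\delta$.
\end{proof}

We reformulate the lemma as an operator inequality. For a tuple $y$ in a unital $C^*$-algebra $B$ and $y'\in\cY_n$, define the self-adjoint elements
\[\nabla_i(y,y'):=y_i\otimes1-1\otimes(y_i')^{t},\qquad\Delta(y,y'):=\sum_{i=0}^{d+1}\nabla_i(y,y')^2\]
of $B\otimes M_n$, where $t$ denotes the transpose. If $B=\Bo(\He)$, we identify $\He\otimes\C^n$ with the Hilbert-Schmidt operators $\C^n\to\He$. Then $\nabla_i(y,y')$ acts by $T\mapsto y_iT-Ty_i'$. Let $p_n\in M_n\otimes M_n$ be the rank one projection onto the multiples of $T=1$. Lemma \ref{gap} and \eqref{perturbedexpander} give, for $y'\in\cY_n$ and $y\in\cZ_n$,
\begin{equation}
\label{laplace}
\Delta(y,y')\geq\frac1{10^4n},\qquad\Delta(y',y')\geq\frac{1-p_n}{10^4n},\qquad\nabla_i(y',y')p_n=0.
\end{equation}

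\subsection{Separating elements}

Let $\U$ be the universal unital $C^*$-algebra generated by a tuple $X=(X_0,\ldots,X_{d+1})$. Each tuple $y$ defines a unital $*$-homomorphism on $\U$, which we write as $u\mapsto u(y)$.

\begin{lem}
\label{separating}
For every $n$ there is a $u_n\in\U$ such that $u_n(y')=1$ for all $y'\in\cY_n$ and $u_n(y)=0$ for all $y\in\cZ_n$.
\end{lem}

\begin{proof}
Let $I_\cY$ and $I_\cZ$ be the closed ideals of elements that vanish on $\cY_n$ and on $\cZ_n$, respectively. We have to show that $1\in I_\cY+I_\cZ$. Otherwise there is an irreducible representation $\sigma$ of $\U$ that vanishes on both ideals.

The quotient $\U/I_\cY$ is a $C^*$-subalgebra of $C(\cY_n,M_n)$, and $\cY_n$ is compact. Hence $\sigma$ is contained in the evaluation at some $y'\in\cY_n$. It is equivalent to this evaluation because $y'$ is irreducible. The evaluations at tuples in $\cZ_n$ are jointly faithful on $\U/I_\cZ$, so by \eqref{laplace} the image of $\Delta(X,y')$ in $(\U/I_\cZ)\otimes M_n$ is invertible. Applying $\sigma\otimes\mathrm{id}$, we find that $\Delta(y',y')$ is invertible. This contradicts $\Delta(y',y')p_n=0$.
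\end{proof}

\section{Summability on the model algebra}
\label{sectionmodel}

In this section we define the algebra $A$ and prove Theorem \ref{model}. We compute its $K$-homology, prove a lower bound valid for every representative of a class, and then construct spectral triples that match this bound up to polynomial factors.

\subsection{The algebra and its $K$-homology}

Form the bounded product of matrix algebras that has one coordinate for each standard tuple $\gamma$. Let $a=(a_0,\ldots,a_{d+1})$ be the tuple in this product whose coordinate at $\gamma$ is $\gamma$.

\begin{deef}
We let $A_0$ be the $C^*$-algebra generated by $a_0,\ldots,a_{d+1}$, and set $A:=A_0+\C1$.
\end{deef}

The algebra $A$ is finitely generated and residually finite-dimensional. The coordinate at $0\cdot\beta_{1,1}$ is a character $\chi$ of $A$ with kernel $A_0$. We write $\pi_n$ and $\tau_n$ for the unital representations of $A$ that send $a$ to $\alpha_n$ and to $\beta_n$, respectively.

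By Lemma \ref{separating}, $z_n:=u_n(a)$ is the central projection that equals $1$ in the coordinate $\alpha_n$ and $0$ in all others. It belongs to $A_0$, and $z_nA\cong M_n$ because $\alpha_n$ is irreducible. For $n\geq1$ we choose a minimal projection $e_n\in z_nA$. Let $I\subseteq A_0$ be the closed ideal $\bigoplus_{n\geq1}z_nA$.

\begin{prop}
\label{ktheory}
The inclusion $I\subseteq A_0$ is a $KK$-equivalence. Consequently, $A$ is $KK$-equivalent to $C(\N\cup\{\infty\})$ and $x\mapsto(m_n(x))_{n\geq0}$ is an isomorphism $K^0(A)\to\prod_{n\geq0}\Z$.
\end{prop}

\begin{proof}
Let $\varrho:A_0\to A_1$ be the surjection given by discarding the coordinates $\alpha_n$. The family of tuples $s\beta_{n,j}$ is stable under multiplication by $t\in[0,1]$. Hence $\varrho(a_i)\mapsto t\varrho(a_i)$ defines a homotopy from the zero map to the identity map of $A_1$, and $A_1$ is contractible.

For $c\in A_1$, let $\ell(c)$ be the element of the product that agrees with $c$ in the coordinates $s\beta_{n,j}$ and equals $W_n^*\tau_n(c)W_n$ in the coordinate $\alpha_n$. This makes sense because $\tau_n|_{A_0}$ factors through $\varrho$. The map $\ell$ is a completely positive contraction. By \eqref{almostcontained},
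\[\|\tau_n(b)W_n-W_n\pi_n(b)\|\to0\quad\mbox{as } n\to\infty\]
when $b$ is a generator, and therefore for all $b\in A_0$. It follows that $b-\ell(\varrho(b))\in I$. Thus $\ker\varrho=I$, and $\ell$ takes values in $A_0$ and splits $\varrho$.

So $0\to I\to A_0\to A_1\to0$ is a semisplit extension with contractible quotient. The six term exact sequences in $KK$-theory show that $I\subseteq A_0$ is a $KK$-equivalence. Finally, $I$ is Morita equivalent to $c_0(\N)$ and $A$ is the unitization of $A_0$, which gives the remaining assertions.
\end{proof}

\subsection{The obstruction}

The important feature of the next estimate is that it holds for every tuple in a fixed neighbourhood of $a$. Any dense $*$-subalgebra contains such a tuple.

\begin{prop}
\label{lowerbound}
Let $(\pi,\He,F)$ be an even bounded Fredholm module over $A$ with $\pi$ unital, and let $x$ be its class. There are $k_0\in\N$ and $c>0$ such that, for every tuple $b$ in $A$ at distance at most $1/32$ from $a$ and every $n\geq1$,
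\[|m_n(x)|\leq nk_0+2n\sum_{i=0}^{d+1}N\Big([F,b_i];\frac c{\sqrt n}\Big).\]
\end{prop}

\begin{proof}
Let $k_0$ and $r_0$ be as in Lemma \ref{indexestimate}, and set $c:=r_0/(200\sqrt{d+2})$. Fix $b$ and $n$, and denote the sum in the statement by $\nu$.

The tuple $y':=\pi_n(b)$ belongs to $\cY_n$, and all other coordinates of $b$ belong to $\cZ_n$. We regard $p:=p_n$ as an element of $z_nA\otimes M_n$. It is a minimal projection there, so $[p]=[e_n]$ in $K_0(A)$. Write $\nabla_i:=\nabla_i(b,y')\in A\otimes M_n$. Applying \eqref{laplace} in each coordinate, we see that
\[\nabla_ip=0\quad\mbox{and}\quad 1-p\leq10^4n\sum_i\nabla_i^2\quad\mbox{in } A\otimes M_n.\]

Let $G:=F\otimes1$, acting on $\He\otimes\C^n$. Then $\nabla_iGp=[\nabla_i,G]p=([b_i,F]\otimes1)p$. For all vectors $\zeta$ we therefore have
\[\|(1-p)Gp\zeta\|^2\leq10^4n\sum_i\big\|([F,b_i]\otimes1)p\zeta\big\|^2.\]
There is a closed subspace of codimension at most $n\nu$ on which each term of the last sum is at most $c^2n^{-1}\|\zeta\|^2$. Hence $N((1-p)Gp;r_0/2)\leq n\nu$. The same argument applies to $G^*$, since $[b_i,F^*]=[F,b_i]^*$. From
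\[[G,p]=(1-p)Gp-\big((1-p)G^*p\big)^*\]
we conclude that $N([G,p];r_0)\leq2n\nu$. The result follows from Lemma \ref{indexestimate}.
\end{proof}

\subsection{Spectral triples in a prescribed class}

\begin{lem}
\label{blocks}
For each $n\geq1$ there is an even Fredholm module $(\rho_n,\He_n,F_n)$ over $A$, with $\rho_n$ unital and $F_n$ a self-adjoint unitary, such that
\[\dim\He_n\leq4n^3,\qquad\max_i\|[F_n,\rho_n(a_i)]\|\leq5n^{-1/2},\]
and whose pairing with $[e_l]$ is $\delta_{ln}$ for all $l\geq0$.
\end{lem}

\begin{proof}
Consider the following two tuples on spaces $\He_n^\pm$ of dimension $n+n^3$:
\[y^+:=\alpha_n\oplus\bigoplus_{r=1}^n\tfrac rn\beta_n,\qquad y^-:=0_{\C^n}\oplus\bigoplus_{r=1}^n\tfrac rn\beta_n.\]
They are direct sums of standard tuples, so they define a graded unital representation $\rho_n$ of $A$ on $\He_n:=\He_n^+\oplus\He_n^-$. The ranks of $\rho_n(e_l)$ on $\He_n^+$ and on $\He_n^-$ differ by $\delta_{ln}$, which gives the pairings.

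Let $\beta''$ be the compression of $\beta_n$ to the orthogonal complement of the range of $W_n$. By \eqref{almostcontained} and its adjoint, $\beta_n$ is at distance at most $2n^{-1/2}$ from $W_n\alpha_nW_n^*\oplus\beta''$. Up to this error and unitary equivalence, $y^+$ and $y^-$ are therefore equal to
\[\alpha_n\oplus\bigoplus_{r=1}^n\tfrac rn\alpha_n\oplus\Gamma\quad\mbox{and}\quad\bigoplus_{r=0}^n\tfrac rn\alpha_n\oplus\Gamma,\qquad\mbox{where }\Gamma:=\bigoplus_{r=1}^n\tfrac rn\beta''.\]
Let $U:\He_n^+\to\He_n^-$ be the unitary that matches the two copies of $\Gamma$, sends the first summand $\alpha_n$ to the summand with $r=n$, and sends the summand with index $r$ to the one with index $r-1$. It intertwines the displayed tuples up to $1/n$. Hence $\|Uy_i^+-y_i^-U\|\leq n^{-1}+4n^{-1/2}$, and we can take $F_n:=\left(\begin{smallmatrix}0&U^*\\U&0\end{smallmatrix}\right)$.
\end{proof}

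\begin{prop}
\label{upperbound}
Every $x\in K^0(A)$ is represented by a spectral triple $(\pi,\He,D)$ with $\pi$ unital, such that for $\lambda>0$ the number of eigenvalues of $D$ in $[-\lambda,\lambda]$ is at most
\[|m_0(x)|+\lambda+4\sum_{1\leq n\leq\lambda^2}n^3|m_n(x)|.\]
\end{prop}

\begin{proof}
Take the direct sum of $|m_0(x)|$ copies of $(\chi,\C,0)$ and, for each $n\geq1$, of $|m_n(x)|$ copies of $(\rho_n,\He_n,\sqrt nF_n)$. The grading is reversed whenever the corresponding $m_n(x)$ is negative. The resulting operator is self-adjoint with compact resolvent. Each $a_i$ preserves its domain and has a commutator of norm at most $5$ with it. We thus have an unbounded Fredholm module whose pairing with $[e_n]$ is $m_n(x)$ for all $n\geq0$. It represents $x$ by Proposition \ref{ktheory}.

To make the representation faithful, enumerate the $\alpha_n$ and the $s\beta_{n,j}$ with rational $s$ as $\gamma^1,\gamma^2,\ldots$. Add the graded representations $\gamma^k\oplus\gamma^k$ with the operators $\lambda_k\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, where $\lambda_k$ is the total dimension of the first $k$ added summands. This does not change the class, and it adds at most $\lambda$ eigenvalues in $[-\lambda,\lambda]$.
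\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
The description of $K^0(A)$ is Proposition \ref{ktheory}. Suppose that $x$ has a $\J_\Phi$-summable representative of any of the three kinds. By Lemma \ref{reduction} we may take it to be bounded, with $\pi$ unital. There is a tuple $b$ at distance at most $1/32$ from $a$ such that $[F,b_i]\in\J_\Phi$ for all $i$. Proposition \ref{lowerbound} then gives a $C>0$ with
\[|m_n(x)|\leq Cn\,\Phi\big(1/(C\sqrt n)\big),\qquad n\geq1.\]
This bound is polynomial in $n$ for $\Phi(r)=1+r^{-p}$ and exponential in $n$ for $\Phi(r)=\exp(r^{-2})$.

Conversely, the eigenvalue count in Proposition \ref{upperbound} is bounded by a polynomial in $\lambda$ if $m_n(x)=O(n^C)$, and by $C'\exp(C'\lambda^2)$ if $m_n(x)=O(C^n)$. The spectral triple is then finitely summable or $\theta$-summable, respectively. Lemma \ref{reduction} provides a bounded representative with the same property.
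\end{proof}

\section{Algebras without summable index pairings}
\label{sectionmain}

On the model algebra, a summable class cannot have large pairings with the projections $z_n$. To prove Theorem \ref{main} we place the model inside a larger algebra in which the classes $[z_n]$ are very large multiples of arbitrary $K$-theory classes. We first check that the obstruction holds in the larger algebra, with bounds that do not depend on that algebra.

\subsection{The obstruction in an extension}

To treat both parities at once, we set $S:=A_0\otimes C(\T)$. Let $w\in C(\T)$ be the standard unitary and define
\[\xi_n^0:=[z_n\otimes1]\in K_0(S),\qquad\xi_n^1:=[z_n\otimes w+1-z_n\otimes1]\in K_1(S).\]
We define self-adjoint contractions $\tilde a_0,\ldots,\tilde a_{d+3}\in S$ by
\[\tilde a_i:=a_i\otimes1\quad(0\leq i\leq d+1),\qquad\tilde a_{d+2}:=a_0\otimes\mathrm{Re}\,w,\qquad\tilde a_{d+3}:=a_0\otimes\mathrm{Im}\,w.\]
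Let $\tilde\U$ be the universal unital $C^*$-algebra generated by self-adjoint elements $X_0,\ldots,X_{d+3}$ of norm at most $2$.

We call a separable unital $C^*$-algebra $E$ \emph{admissible} if it contains $S\otimes\Ko(\ell^2)$ as a closed ideal. We identify $S$ with the corner $S\otimes e_{11}$, and use the same symbols for the $\xi_n^j$ and their images in $K_*(E)$.

\begin{lem}
\label{rigid}
There are $\epsilon>0$ and elements $v_n^0,v_n^1\in\tilde\U$, for $n\geq1$, with the following property. Let $E$ be admissible, and let $b_0,\ldots,b_{d+3}\in E$ be self-adjoint with $\|b_i-\tilde a_i\|\leq\epsilon$. Then $v_n^0(b)$ is a projection representing $\xi_n^0$, and $v_n^1(b)$ is a unitary representing $\xi_n^1$.
\end{lem}

\begin{proof}
Let $f:\R\to[0,1]$ be continuous, with $f=0$ on $(-\infty,1/8]$ and $f=1$ on $[3/8,\infty)$. Choose $\epsilon\in(0,1/200]$ such that $\|f(h)-f(h')\|\leq1/200$ for all self-adjoint operators $h,h'$ of norm at most $2$ with $\|h-h'\|\leq\epsilon$. For a tuple $y$, let $\hat y$ be the tuple with entries $f(y_0)y_if(y_0)$. We define
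\[v_n^0:=u_n(\hat X),\qquad X=(X_0,\ldots,X_{d+1}),\]
with $u_n$ from Lemma \ref{separating}. We claim that $p:=v_n^0(b)$ is a projection and that
\begin{equation}
\label{closeprojection}
\|p-z_n\otimes1\|\leq1/200.
\end{equation}

A non-zero standard tuple $\gamma$ in $M_l$ and a point of $\T$ define an irreducible representation of $S\otimes\Ko$ on $\C^l\otimes\ell^2$. It extends to a unital representation $\rho$ of $E$, and $\rho(\tilde a_i)=\gamma_i\oplus0$ for $i\leq d+1$. These representations, together with those of $E/(S\otimes\Ko)$, are jointly faithful on $E$. It suffices to check the claim in each of them. Let $y:=(\rho(b_0),\ldots,\rho(b_{d+1}))$, so that $\rho(p)=u_n(\hat y)$.

Suppose that $\rho$ vanishes on $S\otimes\Ko$, or that $\gamma=s\beta_{l,j}$ with $s<1/2$. Then $\|\hat y_0\|\leq3/4$, so $\hat y\in\cZ_n$ and $\rho(p)=0=\rho(z_n\otimes1)$.

Otherwise $\rho(\tilde a_0)=sP_0$, where $s\in[1/2,1]$ and $P_0$ is the projection onto $\C^l$. The spectrum of $y_0$ lies within $\epsilon$ of $\{0,s\}$. Hence $P:=f(y_0)$ is a projection, and $\|P-P_0\|\leq1/200$. Choose a unitary $U$ with $U^*PU=P_0$ and $\|U-1\|\leq1/100$. Then
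\[U^*\hat yU=P_0U^*yUP_0=y''\oplus0,\]
where $y''$ is a tuple in $M_l$ whose distance from $\gamma$ is at most $\epsilon+2\|U-1\|<1/32$. The zero tuple belongs to $\cZ_n$. If $\gamma=\alpha_n$, then $y''\in\cY_n$, so $\rho(p)=P$ while $\rho(z_n\otimes1)=P_0$. If $\gamma\neq\alpha_n$, then $y''\in\cZ_n$ and $\rho(p)=0=\rho(z_n\otimes1)$. This proves the claim, and $[p]=\xi_n^0$ follows.

For the odd class, set
\[g_n:=v_n^0(X_{d+2}+iX_{d+3})v_n^0+1-v_n^0,\qquad v_n^1:=g_nf_1(g_n^*g_n),\]
where $f_1(t):=\max(t,1/4)^{-1/2}$. Since $z_na_0=z_n$, it follows from \eqref{closeprojection} that $g_n(b)$ lies within $2\epsilon+3/200\leq1/40$ of the unitary $z_n\otimes w+1-z_n\otimes1$. So $g_n(b)$ is an invertible element representing $\xi_n^1$, and $v_n^1(b)$ is the unitary in its polar decomposition.
\end{proof}

\begin{prop}
\label{universalbound}
For every rate $\Phi$ there are positive integers $R_n$ with the following property. If $E$ is admissible, $j\in\{0,1\}$ and $x\in K^j(E)$ has a $\J_\Phi$-summable representative, then
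\[\lim_{n\to\infty}\frac{\langle x,\xi_n^j\rangle}{R_n}=0.\]
\end{prop}

\begin{proof}
Choose noncommutative polynomials $q_n^j$ in $X_0,\ldots,X_{d+3}$ with $\|q_n^j-v_n^j\|\leq1/n$. By the Leibniz rule there are integers $L_n\geq1$, depending only on $q_n^0$ and $q_n^1$, such that the following holds. For any operator $F$ and any operators $b_i$ of norm at most $2$, the commutator $[F,q_n^j(b)]$ is a sum of at most $L_n$ terms $Y[F,b_i]Y'$ with $\|Y\|\|Y'\|\leq L_n$. We set
\[R_n:=nL_n\Big\lceil\Phi\Big(\frac1{nL_n^2}\Big)\Big\rceil.\]

Now let $E$ and $x$ be given. By Lemma \ref{reduction}, $x$ has a bounded $\J_\Phi$-summable representative $(\pi,\He,F)$ with $\pi$ unital. Let $k_0$ and $r_0$ be as in Lemma \ref{indexestimate}. By density, there are self-adjoint $b_i\in E$ with $\|b_i-\tilde a_i\|\leq\epsilon$, and a constant $C>0$, such that $N([F,b_i];r)\leq C\Phi(r/C)$ for all $i$ and $r$.

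Take $n$ so large that $2\|F\|/n\leq r_0/2$ and $1/n\leq r_0/(2C)$. Lemmas \ref{rigid} and \ref{indexestimate} give
\begin{align*}
|\langle x,\xi_n^j\rangle|&\leq k_0+N\big([F,v_n^j(b)];r_0\big)\leq k_0+N\big([F,q_n^j(b)];r_0/2\big)\\
&\leq k_0+L_n\max_iN\Big([F,b_i];\frac{r_0}{2L_n^2}\Big)\leq k_0+CL_n\Phi\Big(\frac1{nL_n^2}\Big)\leq(k_0+C)\frac{R_n}n.\qedhere
\end{align*}
\end{proof}

\subsection{Prescribing the $KK$-type}

We recall that $KK$-theory of separable $C^*$-algebras is a triangulated category, and that a semisplit extension $0\to J\to E_0\to Q\to0$ gives an exact triangle $\Sigma Q\to J\to E_0\to Q$, where $\Sigma$ denotes suspension \cite[Section 2]{MN}. By Kasparov's description of $KK_1$ in terms of extensions, every element of $KK_0(\Sigma Q,S)\cong KK_1(Q,S)$ is the connecting morphism of a semisplit extension of $Q$ by $S\otimes\Ko$, see \cite{Kasparov} or \cite[Section 17.6]{Blackadar}.

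\begin{lem}
\label{realization}
Let $B$ be separable and $\phi\in KK_0(S,B)$. There are an admissible $C^*$-algebra $E$ and a $KK$-equivalence from $E$ to $B$ whose composition with the inclusion $S\subseteq E$ is $\phi$.
\end{lem}

\begin{proof}
Complete $\phi$ to an exact triangle
\[\Sigma Q\xrightarrow{\ \partial\ }S\xrightarrow{\ \phi\ }B\longrightarrow Q.\]
Choose a semisplit extension $0\to S\otimes\Ko\to E_0\to Q\to0$ with connecting morphism $\partial$. Its triangle and the one above begin with the same morphism. They are therefore isomorphic, by an isomorphism that is the identity on $S$. So $E_0$ has all the required properties except that it need not be unital.

Represent the Cuntz algebra $O_2$ unitally on $\ell^2$, and set
\[E:=E_0\otimes\Ko(\ell^2)+1\otimes O_2\]
inside the multiplier algebra of $E_0\otimes\Ko(\ell^2)$. This is a separable unital $C^*$-algebra and a split extension of $O_2$ by $E_0\otimes\Ko$. As $O_2$ is $KK$-equivalent to $0$, the corner inclusion $E_0\subseteq E$ is a $KK$-equivalence. The ideal $S\otimes\Ko\otimes\Ko\cong S\otimes\Ko$ makes $E$ admissible.
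\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R_n$ be the integers that Proposition \ref{universalbound} associates with $\Phi$. The groups $K_j(B)$ are countable, so for $j=0,1$ we can choose a sequence $(\eta_n^j)_{n\geq1}$ in $K_j(B)$ in which every element occurs infinitely often.

By Proposition \ref{ktheory}, the inclusion $I\otimes C(\T)\subseteq S$ is a $KK$-equivalence. Hence $S$ satisfies the Universal Coefficient Theorem \cite{RS}. Moreover, $K_j(S)$ is free abelian on a basis indexed by $n\geq1$, and $\xi_n^j$ is $n$ times the $n$-th basis element. There is thus a $\phi\in KK_0(S,B)$ with
\[\phi_*(\xi_n^j)=nR_n\eta_n^j\quad\mbox{for all $n$ and $j$.}\]
Let $E$ be given by Lemma \ref{realization}, and identify $K_*(E)$ with $K_*(B)$. Then $\xi_n^j=nR_n\eta_n^j$ in $K_j(E)$.

Suppose that $x\in K^j(E)$ has a $\J_\Phi$-summable representative. By Proposition \ref{universalbound}, the integers $n\langle x,\eta_n^j\rangle$ tend to zero, so they vanish for all large $n$. Every element of $K_j(E)$ equals $\eta_n^j$ for arbitrarily large $n$. Hence $x$ pairs to zero with all of $K_j(E)$.
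\end{proof}

\appendix

\section{Summability and homotopy equivalence}

In this appendix we prove Theorem \ref{homotopy}. The idea is to enlarge the algebra by paths of compact operators. These do not change the homotopy type, and they allow us to remove all but a finite rank part of each commutator.

Let $B$ be separable. By Paschke duality \cite[Chapter 5 and Section 8.4]{HR}, there is a single representation $\pi$ of $B$ on a Hilbert space $\He$ with the following two properties. Every odd class is represented by a module $(\pi,\He,F)$ with $F$ a self-adjoint unitary. Every even class is represented by a module
\[\left(\pi\oplus\pi,\ \He\oplus\He,\ F_U\right),\qquad F_U:=\begin{pmatrix}0&U^*\\U&0\end{pmatrix},\]
with $U$ unitary. One can take for $\pi$ an infinite multiple of a faithful unital representation of the unitization of $B$.

\begin{proof}[Proof of Theorem \ref{homotopy}]
Define the separable $C^*$-algebra
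\[B^\sharp:=\big\{(b,f)\in B\oplus C([-1,1],\Bo(\He)):\ f(0)=\pi(b),\ f(s)-\pi(b)\in\Ko(\He)\mbox{ for all }s\big\}.\]
The projection $B^\sharp\to B$ is a homotopy equivalence. A homotopy inverse is given by the constant functions, and the homotopy replaces $f(s)$ by $f(ts)$ for $t\in[0,1]$.

Write $\pi_s(b,f):=f(s)$. As $s$ runs through $[0,1]$, the triples $(\pi_s,\He,F)$ and $(\pi_s\oplus\pi_{-s},\He\oplus\He,F_U)$ form homotopies of Fredholm modules over $B^\sharp$. At $s=0$ they are pulled back from $B$. Hence every class in $K^*(B^\sharp)$ is represented by one of these modules with $s=1$.

Fix such a module and an element $(b,f)\in B^\sharp$. Consider the compact operator
\[T:=\tfrac12\big(f(1)-Ff(1)F\big)\ \mbox{ in the odd case},\qquad T:=f(1)-U^*f(-1)U\ \mbox{ in the even case}.\]
For a finite rank operator $T'$, set $f'(s):=f(s)-\max(s,0)(T-T')$. Then $(b,f')$ belongs to $B^\sharp$ and lies at distance $\|T-T'\|$ from $(b,f)$. In the odd case $f'(1)-T'$ commutes with $F$. In the even case $f'(1)-T'=U^*f'(-1)U$. In both cases the commutator of $(b,f')$ with the operator of the module has finite rank. Since $T'$ can be taken arbitrarily close to $T$, the $*$-algebra of elements with finite rank commutator is dense in $B^\sharp$.
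\end{proof}

\end{document}
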